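# On the long time validity of the Boltzmann equation in a vessel of arbitrary shape

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We study hard spheres in a bounded smooth domain of $\mathbb R^3$, with specular reflection at the wall. In the Boltzmann–Grad limit, the correlation functions are shown to converge to the products of the solution of the Boltzmann equation, on every time interval on which that solution stays below a Maxwellian. The domain need not be convex, and the initial density, assumed positive, need not be continuous. The long time derivations known so far concern gases without walls. Our proof needs no rate for the probability of recollisions. It uses only that they form a null set for the limit flow, which we obtain by adapting an idea of Pulvirenti, Saffirio and Simonella.

**CONTENTS**

1. Introduction
2. The hard-sphere system
3. The conditional intensity
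4. Assumptions and results
5. The tree expansion
6. Short time estimates
7. Proof of the results
8. Concluding remarks

A. Appendix (on the caustics)

## 1. Introduction

The first theorem leading from Newton's laws to the Boltzmann equation is due to O. Lanford [La]. It concerns hard spheres and covers a fraction of the mean free time. Detailed proofs, and extensions to short range potentials, can be found in [Ki, CIP, GST, PSS]. The equation is

$$
(\partial_t+v\cdot\nabla_x)f=\int_{\mathbb R^3\times S^2}\big((v-v_*)\cdot\omega\big)_+\,f(v')f(v_*')\,d\omega\,dv_*-\nu f, \tag{1.1}
$$

where $\nu=\pi\int|v-v_*|f(v_*)\,dv_*$ and

$$
v'=v-[(v-v_*)\cdot\omega]\,\omega,\qquad v_*'=v_*+[(v-v_*)\cdot\omega]\,\omega .
$$

The restriction on time was removed for a rare cloud in vacuum in [IP], and in general by Y. Deng, Z. Hani and X. Ma, in the whole space [DHM1] and on the torus [DHM2]. Their derivation lasts as long as the Boltzmann solution is regular; see [BGSS2] for an exposition. It has since been extended to tori of higher dimension [Hu] and to short range potentials [DJW, OA].

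To our knowledge, none of these long time results allows a wall. With walls, there are complete short time proofs for special geometries or special reflection laws, such as the specular half-space [Do] and a diffusely reflecting boundary [LB]. The difficulty lies in the recollisions. The method of [DHM1] gains powers of the diameter from many recollisions at once, by computations on straight trajectories. A curved wall focuses trajectories, produces grazing orbits, and may reflect a particle many times between two collisions.

In this paper we derive (1.1) for long times in an arbitrary smooth vessel.

We start from the treatment of recollisions by M. Pulvirenti, C. Saffirio and S. Simonella [PSS], who work for short times in the whole space. They compare the virtual trajectories of the *limit* flow, and show that exact meetings form a null set by integrating over *times* rather than over scattering angles. In this way they need no information on the cross-section. The same principle dispenses with information on the wall. Changing the speed of a billiard particle changes only the times at which it traverses its path, and this destroys an exact meeting (Lemma 1).

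A null set comes with no rate, and our main task is to show that none is needed. For this we follow the *conditional intensity*, that is, the density for finding one more particle given the exact state of all the others. It yields a notion of chaos which, if valid up to time $t$, remains valid up to time $t+\tau_0$, with $\tau_0$ independent of $t$.

Several tools are borrowed. The conditional intensity and its basic identity are due to Papangelou, Georgii, Nguyen and Zessin [Pa, Ge, NZ]. Dynamical clusters go back to Sinai and were used in the Boltzmann–Grad limit in [BGSS1]. Positive tree expansions with survival factors appear in [MT]. Proposition 3 is proved by the Kirkwood–Salsburg contraction [Ru]. As in [DHM1], we divide time into layers whose length is fixed by a bound on the Boltzmann solution.

Sections 2 and 3 introduce the system and the conditional intensity, and Section 4 states the results. Sections 5 and 6 describe the trees and estimate them in one time layer. The proof is in Section 7. The Appendix contains the estimate on the focusing produced by the wall.

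## 2. The hard-sphere system

### 2.1 Statistical description

Let $\Omega\subset\mathbb R^3$ be a bounded open set with smooth boundary. The centers of the spheres move freely in $\Omega$, are reflected specularly on $\partial\Omega$, and collide elastically at distance $\varepsilon$. A configuration $\xi$ is a finite set of states $z=(x,v)$. We adopt the Boltzmann–Grad scaling $\mu=\varepsilon^{-2}$, and put $d\xi=\mu^n dz_1\cdots dz_n/n!$ on configurations of $n$ particles.

For almost every configuration without overlaps, the flow $\Phi_t$ exists for all times, with finitely many collisions and reflections in bounded intervals. It preserves $d\xi$ ([MPPP], [CIP, Section 4.2]).

The state $\xi_t$ of the gas has law $W_t(\xi)\,d\xi$, where

$$
W_0(\xi)=\frac1{\mathcal Z}\prod_{z\in\xi}f_0(z)\;\mathbb 1\{\text{no overlaps}\},\qquad W_t=W_0\circ\Phi_{-t}. \tag{2.1}
$$

Here $\mathcal Z\ge1$ is the normalization, and $W_t=0$ where the flow is undefined. The rescaled correlation functions are

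$$F_n(t,Z)=\int W_t(\xi\cup Z)\,d\xi,\qquad Z=\{z_1,\dots,z_n\}.$$

They satisfy $F_n(0)\le f_0^{\otimes n}$. We write $\langle v\rangle^2=1+|v|^2$ and $w(\xi)=\sum_{z\in\xi}\langle v\rangle^2$. The flow conserves $w$.

### 2.2 Lines and the two-body scattering

Fix $T>0$. A *line* is an orbit $\ell(u)=(x_\ell(u),v_\ell(u))$, $u\in[0,T]$, of a single particle in $\Omega$, reflections included. We identify a line with its state at any given time. Neither its speed nor the Lebesgue measure $d\ell$ depends on that time.

A line is *regular* if its speed is nonzero and, on a neighbourhood of $[0,T]$, it has finitely many reflections, all transversal. Regular lines form an open set of full measure. Near a regular line, positions are Lipschitz functions of the data, and the flow is smooth and symplectic between times which are not reflection times.

Two trajectories *meet* if they have the same position at some time. They *touch* if they are within distance $\varepsilon$ at some time. For a Lipschitz curve $b$ on an interval $I$,

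$$
\mathbb 1\{\ell\text{ touches }b\}\le \mathbb 1\{|x_\ell-b|\le2\varepsilon\text{ at the start of }I\}+\frac1\varepsilon\int_I\big(|v_\ell|+|\dot b|\big)\,\mathbb 1\{|x_\ell-b|\le2\varepsilon\}\,du . \tag{2.2}
$$

Indeed, if the first term vanishes, the distance must decrease from $2\varepsilon$ to $\varepsilon$. Integrating in $\ell$ gives

$$
\big|\{\ell:\ |v_\ell|\le V,\ \ell\text{ touches }b\}\big|\le C_V\,\varepsilon^2\Big(\varepsilon+\int_I(1+|\dot b|)\,du\Big). \tag{2.3}
$$

**Vertices.** A *vertex* on $\ell$ has parameters $(u,\omega,v_*)$. If $\ell(u)=(x,v)$, it defines three new lines by their states at time $u$:

- the *partner* $\ell_*=(x+\varepsilon\omega,v_*)$;
- the two *scattered lines* $(x,v')$ and $(x+\varepsilon\omega,v_*')$.

The vertex is *forward* if $\ell,\ell_*$ are incoming, and *backward* if they are outgoing. The definition makes sense also for $\varepsilon=0$. Lines in contact with $\ell$, counted with their number of incoming (or of outgoing) contacts, are parametrized by

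$$
\mu\,d\ell_*=B\,du\,d\omega\,dv_*,\qquad B=|(v-v_*)\cdot\omega| . \tag{2.4}
$$

Parameters with $x+\varepsilon\omega\notin\Omega$ do not occur in (2.4). They have vanishing measure, and for them we define the new lines as if $\varepsilon$ were zero.

## 3. The conditional intensity

We shall assume $f_0>0$. Then $W_t>0$ almost everywhere on configurations without overlaps, and we can set

$$
\lambda_t(Z|\xi)=\frac{W_t(\xi\cup Z)}{W_t(\xi)},\qquad\text{so that}\qquad F_n(t,Z)=\mathbb E\,\lambda_t(Z|\xi_t). \tag{3.1}
$$

If $Z$ is a set of lines, their states at time $t$ are meant. The definition gives

$$
\lambda_t(Z\cup Z'|\xi)=\lambda_t(Z|\xi\cup Z')\,\lambda_t(Z'|\xi), \tag{3.2}
$$

and, for $g\ge0$, the Georgii–Nguyen–Zessin identity

$$
\mathbb E\sum_{\gamma\subset\xi_t}g(\gamma,\xi_t\setminus\gamma)=\int d\gamma\;\mathbb E\big[\lambda_t(\gamma|\xi_t)\,g(\gamma,\xi_t)\big]. \tag{3.3}
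$$

Moreover, $\lambda_t(Z|\xi)$ is constant along the motion as long as the trajectories of $Z$ do not touch those of $\xi$.

We shall evaluate $\lambda_t$ on lines which are aimed at each other in the future. Their joint distribution is singular, but each of them has a bounded density.

**Definition 1.** A *test family at time $t$* is a tuple of lines $\ell_1^\varepsilon(p),\dots,\ell_n^\varepsilon(p)$, $\varepsilon\ge0$, depending measurably on a parameter $p$ in a finite measure space, such that:

(a) the speeds are bounded, and the image of $dp$ under each $\ell_i^\varepsilon$ has a bounded density with respect to $d\ell$, uniformly in $\varepsilon$;

(b) for almost every $p$, we have $\ell_i^\varepsilon\to\ell_i^0$, the lines $\ell_i^0$ are regular, and no two of them meet during $[0,t]$.

## 4. Assumptions and results

**Hypothesis 1.** The function $f_0$ is measurable and strictly positive.

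**Hypothesis 2.** Equation (1.1), with specular reflection and datum $f_0$, has a mild solution $f$ on $[0,T]$. That is, (1.1) holds in integral form along almost every line. For some $C_0,\beta>0$,

$$
0\le f(t,x,v)\le C_0M(v),\qquad M(v)=e^{-\beta|v|^2},\qquad t\in[0,T].
$$

Neither $C_0$ nor $T$ is assumed small.

**Theorem 1.** *Under Hypotheses 1 and 2, for every $t\in[0,T]$ and $n\ge1$,*

$$
\lim_{\varepsilon\to0}\ \big\|F_n(t)-f(t)^{\otimes n}\big\|_{L^1((\Omega\times\mathbb R^3)^n)}=0 .
$$

*In particular, $\varepsilon^2\sum_{z\in\xi_t}\varphi(z)\to\int\varphi f(t)$ in probability, for every bounded measurable $\varphi$.*

Convergence in $L^1$ says nothing about colliding configurations, so it cannot be iterated in time. We propagate a stronger property.

**Definition 2.** The gas is *chaotic at time $t$* if there is a measurable family of laws of random variables $\Lambda_t(\ell)\in(0,\infty)$, with $\mathbb E\Lambda_t(\ell)=f(t,\ell(t))$ for almost every $\ell$, such that the following holds. For every test family at time $t$, put $Z_I=\{\ell_i^\varepsilon:i\in I\}$ for $I\subset\{1,\dots,n\}$. Then the Lévy–Prokhorov distance between the laws of

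$$
\big(\lambda_t(Z_I|\xi_t)\big)_I\qquad\text{and}\qquad\Big(\prod_{i\in I}\Lambda_t(\ell_i^0)\Big)_I
$$

tends to zero in $dp$-measure. Here the variables $\Lambda_t(\ell^0_i)$ are independent.

**Theorem 2.** *Under Hypotheses 1 and 2, the gas is chaotic at every time $t\in[0,T]$.*

### 4.1 General strategy of the proof

We assume chaos up to time $t$ and deduce it at a time $s\le t+\tau_0$, in four steps.

- After a small set of lines is discarded, the conditional intensity has bounded mean on every ball of radius $2\varepsilon$, at every future time (Section 7.2).
- Hence almost all particles belong to small collision clusters during $[t,s]$ (Section 7.3).
- This allows us to compute the probability that given segments are not touched (Section 7.4).
- Inserting or removing a particle at time $s$ alters only a few states at time $t$. Thus $\lambda_s$ is a ratio of two values of $\lambda_t$ (Section 7.5).

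**Notation.** The limit $\varepsilon\to0$ is taken along an arbitrary sequence. The constants $C$ and $\tau_0$ depend only on $C_0,\beta,T$. Constants $C'$ may depend also on $\Omega$ and on cutoffs, but not on $\varepsilon$. We write $M(\ell)=M(v_\ell)$ and $\langle\ell\rangle=\langle v_\ell\rangle$.

## 5. The tree expansion

### 5.1 The control of recollisions

The following lemma is the counterpart, in a vessel, of the null-set lemma of [PSS, Section 7.2].

**Lemma 1.** *(i) Fix a regular line $y$, a time $u$ and $x\in\Omega$. For almost every $v$ such that the line with state $(x,v)$ at time $u$ is regular, this line does not meet $y$ at any time other than $u$.*

*(ii) Put a vertex on one line of a test family at time $t$, with Lebesgue measure on $(u,\omega,v_*)\in(t,T)\times S^2\times\{|v_*|\le V\}$. Adding the three new lines gives a test family at time $t$. For almost all parameters, at $\varepsilon=0$, the only meetings involving a new line are those among the lines of the vertex at time $u$.*

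*The same holds if we add instead the four scattered lines given by two independent choices of $\omega$.*

*Proof.* (i) Write $v=ce$ with $c>0$ and $e\in S^2$. The geometric path through $x$ depends only on $e$. It can share a segment with the path of $y$ only for countably many $e$, because a segment determines the whole billiard path.

For any other $e$, the two paths have countably many crossings. At each crossing, the signed arclength $L$ from $x$ and the passage time $r$ of $y$ do not depend on $c$. A meeting at time $r\ne u$ requires $c=L/(r-u)$. This excludes countably many speeds.

(ii) For fixed $(u,\omega)$, translation by $\varepsilon\omega$ and the map $(v,v_*)\mapsto(v',v_*')$ preserve Lebesgue measure. So the new lines have bounded densities. They are therefore almost surely regular at $\varepsilon=0$, and they converge by continuity of the flow.

Now set $\varepsilon=0$. Two distinct regular lines meet finitely many times, so almost surely no other old line passes through the vertex. Given the old lines and $u$, each of $v_*,v',v_*'$ has an absolutely continuous law. By (i), no new line meets an old one away from the vertex.

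Finally, consider two new lines. The difference of their velocities at the vertex is almost surely nonzero. It is a function of $v-v_*$ and of the unit vectors which is covariant under rotations and dilations, so it has an absolutely continuous law. Translating $v$ and $v_*$ together shows that the two velocities are jointly absolutely continuous, given the position and time of the vertex. Apply (i) once more. ∎

By (i), independent lines with bounded speeds and bounded densities form a test family at every time.

### 5.2 Clusters and trees

Fix a layer $[t,s]$ and put $\tau=s-t$. The *clusters at time $u$* are the connected components of the graph of the collisions in $[t,u]$. When no time is specified, $u=s$. We identify a cluster with the set $\gamma$ of its states at time $t$.

A configuration of $n$ particles is *simple* if, evolving alone on $[t,s]$, it has exactly $n-1$ collisions and they connect it. Its trajectories consist of *segments* of lines, separated by collisions.

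We parametrize simple configurations by trees. An *end* is a line followed forward or backward from a given time.

- A forward end either reaches time $s$ or stops at a forward vertex. From that vertex the two scattered lines start as forward ends, and the partner starts as a backward end.
- A backward end either reaches time $t$ or stops at a backward vertex. From that vertex the two scattered lines start as backward ends, and the partner starts as a forward end.

A *tree* $\mathcal T$ rooted at $\ell$ is grown from two ends on $\ell$, a forward end started at $t$ and a backward end started at $s$. We require that they overlap, and call their common part the *root segment*. The measure $d\mathcal T$ is the sum over shapes of $\prod B\,du\,d\omega\,dv_*$, with one factor for each vertex.

The root segment and the other ends of a tree with $n-1$ vertices make up $n$ trajectories. The $n$ backward ends which reach time $t$ are the *initial lines*. Their total weight is

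$$
w(\mathcal T)=\langle\ell\rangle^2+\sum_{\rm vertices}\langle v_*\rangle^2 . \tag{5.1}
$$

The tree is *admissible* if the trajectories are a true hard-sphere motion in $\Omega$. We have

$$
\varepsilon^2\int_{\rm simple}d\gamma\sum_{\text{segments of }\gamma}g(\ell,\gamma)=\int d\ell\int d\mathcal T\;\mathbb 1\{\mathcal T\text{ admissible}\}\,g(\ell,\mathcal T), \tag{5.2}
$$

where on the left $\ell$ is the line of the segment.

To prove (5.2), take a vertex whose three new ends contain no further vertex. If it is forward, (2.4) replaces the initial state of the partner by the parameters of the vertex. If it is backward, do the same with the states at time $s$, which carry the same measure by Liouville's theorem. Then proceed by induction.

The same change of variables applies to any configuration whose first $n-1$ collisions connect it, later contacts being ignored. By (2.4) and (5.2), simple configurations in contact with a given line are parametrized by a vertex on that line, followed by a tree rooted at the partner whose root segment contains the contact time.

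The following consequence of Lemma 1 will be used constantly. *When trees of bounded weight are grown from a test family at time $t$, all their lines together form again a test family. For almost all parameters and small $\varepsilon$, the new lines have no contacts except near their vertices.* In particular these trees are admissible.

## 6. Short time estimates

**Lemma 2.** *If $\tau_0$ is small and $\tau\le\tau_0$, then for every root $\ell$*

$$
\int d\mathcal T\prod_{\rm vertices}\Big(2C_0\,M(v_*)\,e^{\beta\langle v_*\rangle^2/2}\Big)\le e^{\beta\langle\ell\rangle^2/8}. \tag{6.1}
$$

*Proof.* Call $c(v_*)$ the factor in the product. Choose $\kappa$ so that

$$\int B\,c(v_*)\,e^{\beta\langle v_*\rangle^2/16}\,d\omega\,dv_*\le\kappa\langle v\rangle^2,$$

and require $\kappa\tau_0\le\beta/16$. Put $U_+(u,v)=e^{\kappa(s-u)\langle v\rangle^2}$ and $U_-(u,v)=e^{\kappa(u-t)\langle v\rangle^2}$. Conservation of energy gives

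$$
1+\int_u^s\!dr\!\int B\,c(v_*)\,U_-(r,v_*)U_+(r,v')U_+(r,v_*')\,d\omega\,dv_*\le1+\kappa\langle v\rangle^2\!\int_u^s\!U_+(r,v)\,dr=U_+(u,v).
$$

The symmetric inequality holds for $U_-$. By induction on the depth, $U_\pm$ bound the total weight of what can grow on one end. The root has two ends, which gives (6.1). ∎

For a tree at $\varepsilon=0$, let $f(\mathcal T)$ be the product of $f(t,\cdot)$ over its initial lines. By (5.1), $f(\mathcal T)\le C_0M(\ell)\prod C_0M(v_*)$. Hence

$$
\int d\mathcal T\,f(\mathcal T)\,e^{\beta w(\mathcal T)/2}\le C\,M(\ell)^{3/8}. \tag{6.2}
$$

For the trees in contact with a line of velocity $v$ at a given time, it follows that

$$
\int B\,d\omega\,dv_*\int d\mathcal T\,f(\mathcal T)\,e^{\beta w(\mathcal T)/2}\le C_1\langle v\rangle, \tag{6.3}
$$

with $C_1=C_1(C_0,\beta)$.

If $Y$ is a union of segments, we denote by $\nu(Y)$ the time integral of $\nu$ along $Y$.

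**Lemma 3.** *At $\varepsilon=0$, for $u\in(t,s]$ and almost every root $\ell$,*

$$
\int d\mathcal T\;\mathbb 1\{u\in\text{root segment}\}\,f(\mathcal T)\,e^{-\nu(\mathcal T)}=f(u,\ell(u)).
$$

*Proof.* We may start both ends of the root at time $u$. Give a backward end the value of $f$ at its starting state, and a forward end the value $1$.

These values satisfy the recursion obtained by following an end, with the factor $e^{-\int\nu}$, until it stops. For backward ends, the recursion is the mild form of (1.1). For forward ends, it is the identity

$$1=e^{-\int_u^s\nu}+\int_u^s\nu\, e^{-\int_u^r\nu}\,dr .$$

Iterating $k$ times gives a partial sum of the series and a remainder made of unfinished trees with at least $k$ vertices. The product of $f$ over their backward ends is again at most $C_0M(\ell)\prod C_0M(v_*)$. The proof of Lemma 2 applies to unfinished trees, and the factor $2$ at each vertex shows that the remainder is $O(2^{-k})$. ∎

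## 7. Proof of the results

### 7.1 The convergence problem: preliminary considerations

At time zero, $\lambda_0(Z|\xi_0)=\prod_{z\in Z}f_0(z)$ unless there is an overlap, and for a test family an overlap has vanishing probability. By Lusin's theorem and Definition 1(a), $f_0(\ell_i^\varepsilon(0))\to f_0(\ell^0_i(0))$ in measure. So the gas is chaotic at time zero, with $\Lambda_0=f_0$.

From now on we assume that it is chaotic at all times in $[0,t]$, and fix $s\in(t,T]$ with $\tau=s-t\le\tau_0$. We write $\Lambda(\cdot)$ for a product of independent variables $\Lambda_t$ over a set of lines, or over the initial lines of a tree. Thresholds on conditional intensities are chosen outside the countably many atoms of the limit laws, so that sharp cutoffs pass to the limit.

**Uniform integrability.** For $r\le t$, conservation of mass and energy gives

$$
\int\langle\ell\rangle^2\,\mathbb E\lambda_r(\ell|\xi_r)\,d\ell\le\int\langle v\rangle^2f_0=\int\langle\ell\rangle^2\,\mathbb E\Lambda_r(\ell)\,d\ell . \tag{7.1}
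$$

Together with convergence in law, this shows that $\lambda_r(\ell|\xi_r)$ is uniformly integrable for $\langle\ell\rangle^2d\ell\otimes\mathbb P$, and that large speeds contribute uniformly little.

Suppose then that a property of $(\ell,\xi_r)$ has small $d\ell\otimes\mathbb P$-measure on a large ball of velocities. By (3.3), the particles $y$ for which $(y,\xi_r\setminus y)$ has that property carry a small fraction of the expected mass and energy.

**The main difficulty.** By (2.3), a small set of exceptional particles rarely touches an *independent* line. The other particles of the gas are not independent lines, and the exceptional ones might be aimed at them. Truncating $\lambda_t$ at a level $A$ bounds this effect by a factor $A$, but $A$ must tend to infinity. We need a bound independent of the truncation.

### 7.2 A local bound on the conditional intensity

**Proposition 1.** *There is a constant $C$ with the following property. For all $V,\eta>0$ there is a set of lines $G=G(\xi_t)$, measurable in $\xi_t$, such that*

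$$
\limsup_{\varepsilon\to0}\ \mathbb E\,\big|\{\ell\notin G:\ |v_\ell|\le V\}\big|\le\eta, \tag{7.2}
$$

*and, for $\varepsilon$ small, almost surely, for all $u\in[t,T]$ and $x\in\mathbb R^3$,*

$$
\int_G\lambda_t(\ell|\xi_t)\,M(\ell)^{-1/2}\,\mathbb 1\{|x_\ell(u)-x|\le2\varepsilon\}\,d\ell\le C\varepsilon^3 . \tag{7.3}
$$

We first record a rough bound, which does not use chaos.

**Lemma 4.** *Given $\eta'>0$, there is $A'$ such that the following holds for any time $\sigma$ and any collection of at most $\varepsilon^{-9}$ measurable sets $S\subset\Omega\times\mathbb R^3$. With probability tending to one, at most $\eta'\mu$ particles can be deleted from $\xi_\sigma$ so that each $S$ contains at most $A'\big(\mu\int_SM+|\log\varepsilon|\big)$ of the others.*

*Proof.* As long as some $S$ violates the bound, delete all its remaining particles. This produces disjoint groups of $m_j$ particles in sets $S_j$, each exceeding the bound for its set.

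Conservation of energy gives $W_\sigma\le\prod C_0M$, and hence $F_n(\sigma)\le e^{C'\mu}(C_0M)^{\otimes n}$. So a given sequence $(S_j,m_j)$ occurs with probability at most

$$
e^{C'\mu}\prod_j\frac{\big(C_0\mu\int_{S_j}M\big)^{m_j}}{m_j!}\le e^{C'\mu}\prod_j\Big(\frac{e^2C_0}{A'}\Big)^{m_j}e^{-m_j}.
$$

For large $A'$, the sum of $e^{-m}$ over all $S$ and all $m\ge A'|\log\varepsilon|$ is at most $1/2$. Thus $\sum m_j>\eta'\mu$ has probability at most $2e^{C'\mu}(e^2C_0/A')^{\eta'\mu}$, which tends to zero if $A'$ is large. ∎

*Proof of Proposition 1.* We construct $G$ by discarding several sets of lines. The expected measure of each will be, in the limit, an arbitrarily small fraction of $\eta$. First we keep only lines of speed at most $V$ in a large compact set $\mathcal K$ of regular lines. Let $\mathcal K'$ be a compact neighbourhood of $\mathcal K$ consisting of regular lines.

**The last encounter.** The configuration $\xi_t$ determines the trajectories of the gas on $[0,t]$. If $\ell$ touches none of them, then $\lambda_t(\ell|\xi_t)=f_0(\ell(0))\le C_0M(\ell)$. Such lines contribute at most $C\varepsilon^3$ to (7.3).

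Otherwise, let $r\le t$ be the last time at which $\ell$ touches a particle, and let $y$ be the line of that particle. Unless $r=t$, the line $\ell$ is the partner at a backward vertex $(r,\omega,v)$ on $y$. Fix a small $\theta>0$, and let $\sigma\in\theta\mathbb Z$ satisfy $\sigma<r\le\sigma+\theta$. We keep $\ell$ only if:

(a) $y\in\mathcal K$, $\ A^{-1}\le\lambda_r(y|\xi_r\setminus y)\le A$, and $\lambda_t(\ell|\xi_t)\le A$;

(b) $\sigma+3\theta\le t$, and $x_y(r)$ is at distance at least $\sqrt\theta$ from $\partial\Omega$;

(c) neither $y$ nor the two scattered lines touch another particle during $[\sigma,r]$.

By (2.4), the expected measure of the lines having a contact of a given kind is at most

$$\int_0^tdr\ \varepsilon^2\,\mathbb E\sum_{y\in\xi_r}\int B\,\mathbb 1\{\text{that kind}\}\,d\omega\,dv .$$

Use (7.1) at each time $r$, dominated convergence in $r$, and tightness of $\lambda_t$. They show that (a) discards little if $\mathcal K$ and $A$ are large.

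Now let $\theta\to0$ with $\mathcal K$ and $A$ fixed. Condition (b) discards little, by (2.3) and the same formula. For (c), apply (3.3) to $y$ at time $r$. By (a), the law of the other particles is then bounded by $A$ times the law of $\xi_r$, independently of $(y,\omega,v)$. The three lines have bounded densities, so (2.3) bounds the discarded measure by $C'A(\theta+\varepsilon)$, with $C'$ independent of $\theta$.

For small $\theta$, (b) implies that the scattered lines have no reflection in $[\sigma,r]$, and so no second contact. Following the gas backward to time $\sigma$, with and without $\ell$, we find

$$
\lambda_t(\ell|\xi_t)=h(y)\,N,\qquad h(y)=\frac1{\lambda_\sigma(y|\xi_\sigma\setminus y)},\qquad N=\lambda_\sigma(\text{scattered lines}\,|\,\xi_\sigma\setminus y). \tag{7.4}
$$

Here $A^{-1}\le h\le A$ and $N\le A^2$.

**Averaging over the impact vector.** Divide $S^2$ into finitely many small pieces, independent of $\varepsilon$. Choose them so that varying $\omega$ within a piece, at fixed $(y,r,v)$, keeps $\ell\in\mathcal K$ inside $\mathcal K'$ and moves its position by at most $\varepsilon$ throughout $[0,T]$. Let $S_\omega$ be the outgoing part of the piece containing $\omega$. We keep $\ell$ only if

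(d) $\displaystyle\int_{S_\omega}B\,(N\wedge A^2)\,d\tilde\omega\le2C_0^2\,M(v)M(y)\int_{S_\omega}B\,d\tilde\omega$.

To estimate what is discarded, apply (3.3) to $y$ at time $\sigma$, at the cost of a factor $A$. By the last assertion of Lemma 1 and chaos at time $\sigma$, the values of $N\wedge A^2$ at two independent impact vectors are asymptotically independent. So the left side of (d) converges in probability to its limiting mean.

The limiting mean of $N\wedge A^2$ is at most a product of two values of $f(\sigma)$. By conservation of energy it is at most $C_0^2M(v)M(y)$. Hence (d) discards a vanishing measure.

**Reduction to a sum over particles.** Write the integral (7.3) in the variables $(y,r,\omega,v)$ and use (7.4). On each piece $S_\omega$ which contributes, apply (d). This replaces $N$ by $2C_0^2M(v)M(y)$, the set $\mathcal K$ by $\mathcal K'$, and the radius $2\varepsilon$ by $3\varepsilon$. After increasing the radius to $4\varepsilon$, we may restrict $(u,x)$ to a net of mesh $\varepsilon^2$, which has $O(\varepsilon^{-8})$ relevant points.

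After each contact, $\ell$ and $y$ stay within $2\varepsilon$ for a time $\varepsilon/(1+|v|+|v_y|)$. By (b), these time intervals are disjoint for different contacts. Therefore the remaining part of (7.3) is at most $C\varepsilon^3\int\rho\,dm$, where

$$
\rho(r,q)=\varepsilon^{-6}\int_{\mathcal K'}M(\ell)^{1/4}\,\mathbb 1\{|x_\ell(u)-x|\le4\varepsilon,\ |x_\ell(r)-q|\le2\varepsilon\}\,d\ell,\qquad 0\le r\le t-\theta, \tag{7.5}
$$

$$
m=\varepsilon^2\sum_{\sigma\le t-3\theta}\ \sum_{y}h(y)\,M(y)^{1/2}\int_\sigma^{\sigma+2\theta}\delta_{(r,x_y(r))}\,dr .
$$

The inner sum runs over $y\in\xi_\sigma\cap\mathcal K$ with $A^{-1}\le h(y)\le A$.

Lemma 5 of the Appendix gives, for any $\zeta>0$, a bound $\rho\le\rho_1+\rho_2$. The function $\rho_1$ is constant on the cubes of a fixed grid and satisfies $\int\rho_1\le C$. The function $\rho_2$ contains the caustics and satisfies $\int\rho_2\le\zeta$.

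**The regular part.** Let $g\ge0$ be bounded with bounded support. Let $0\le\chi\le1$ be continuous, equal to $1$ on $[1/A,A]$, and supported in $[1/(2A),2A]$. Put

$$X=\varepsilon^2\sum_{y\in\xi_\sigma}g(y)\,h(y)\,\chi(1/h(y)).$$

By (3.3), $\mathbb EX\to\int g\,\mathbb E\chi(\Lambda_\sigma)\le\int g$. By (3.2) and (3.3), up to $O(\varepsilon^2)$,

$$
\mathbb EX^2=\iint g(y)g(y')\,\mathbb E\Big[\frac{\lambda_\sigma(y'|\xi_\sigma)}{\lambda_\sigma(y'|\xi_\sigma\cup y)}\,\chi\big(\lambda_\sigma(y|\xi_\sigma\cup y')\big)\,\chi\big(\lambda_\sigma(y'|\xi_\sigma\cup y)\big)\Big]dy\,dy' .
$$

The bracket is at most $2A\lambda_\sigma(y'|\xi_\sigma)$, which is uniformly integrable. Chaos at time $\sigma$ then gives $\operatorname{Var}X\to0$.

There are finitely many times $\sigma$ and finitely many relevant cubes. So, with probability tending to one, $m(\text{cube})\le C\,|\text{cube}|$ for every cube. On this event, $\int\rho_1\,dm\le C$ for all $(u,x)$ simultaneously.

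**The caustics.** For each $\sigma$ and each point of the net, put

$$k_\sigma(y)=\mathbb 1_{\mathcal K}(y)\int_\sigma^{\sigma+2\theta}\rho_2(r,x_y(r))\,dr .$$

Lemma 5 gives $k_\sigma\le C'\varepsilon^{-3/2}$ and $\sum_\sigma\int k_\sigma M\le C\zeta$.

Apply Lemma 4, at each time $\sigma$, to $\mathcal K$ and to all nonempty sets $\{k_\sigma>2^j\}$ with $2^j\ge\varepsilon$. Discard the lines whose last encounter is with a deleted particle, and omit those particles from $m$. By (2.3) the discarded measure is at most $C'\eta'$, with $C'$ independent of $\zeta$. We take $\eta'$ small, which fixes $A'$. Summing over the dyadic levels,

$$
\int\rho_2\,dm\le CAA'\zeta+C'\varepsilon^{1/2}|\log\varepsilon| .
$$

This is at most $1$ if $\zeta$, which is chosen last, and $\varepsilon$ are small.

On the two exceptional events, whose probability vanishes, we set $G=\emptyset$. Then (7.2) and (7.3) hold. ∎

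### 7.3 Size of the clusters

Call $\gamma\subset\xi_t$ *$(K,A)$-tame* if it is simple, $w(\gamma)\le K$, and $\lambda_t(\gamma|\xi_t\setminus\gamma)\le A$. This $A$ is unrelated to the one in the previous proof.

**Proposition 2.** *If $\tau_0$ is small, then for every $\delta>0$ and all large $K,A$,*

$$
\limsup_{\varepsilon\to0}\ \varepsilon^2\,\mathbb E\sum_{\text{clusters }\gamma\text{ not tame}}w(\gamma)\le\delta .
$$

*Proof.* **The lines of tame configurations.** Put

$$
D(\ell)=\int d\mathcal T\;\mathbb 1\{\mathcal T\text{ admissible},\ w(\mathcal T)\le K\}\;w(\mathcal T)\,\big(\lambda_t(\mathcal T|\xi_t)\wedge A\big),
$$

where the trees are rooted at $\ell$ and $\lambda_t$ is evaluated on their initial lines. Let $\bar D(\ell,a)$ be the same integral at $\varepsilon=0$, with the last factor replaced by $\mathbb E[\Lambda(\mathcal T)\wedge A\mid\Lambda_t(\ell)=a]$.

Two trees grown independently from the same root form a test family. Expanding the square and using chaos at time $t$, we get

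$$
\int d\ell\;\mathbb E\,\big|D(\ell)-\bar D\big(\ell,\lambda_t(\ell|\xi_t)\big)\big|^2\longrightarrow0 .
$$

By (5.1), Lemma 2 and the bound $w\le Ce^{\beta w/8}$, we have $\bar D(\ell,a)\le C_2\,(a+M(\ell))\,M(\ell)^{-1/4}$. The two terms correspond to $\ell$ being an initial line or not, and $C_2$ does not depend on $K$ or $A$.

Take $G$ from Proposition 1, with $V=\sqrt K$. Let $G'(\xi_t)$ be the set of $\ell\in G$ such that

$$D(\ell)\le2C_2\big(\lambda_t(\ell|\xi_t)+M(\ell)\big)M(\ell)^{-1/4}.$$

Then $G'$ still satisfies (7.2). By (7.3), for all $u\in[t,T]$ and all $x$,

$$
\int_{G'}D(\ell)\,\langle\ell\rangle\,\mathbb 1\{|x_\ell(u)-x|\le2\varepsilon\}\,d\ell\le C\varepsilon^3 . \tag{7.6}
$$

**Bad particles.** Say that $\gamma\subset\xi_t$ *passes* if it is tame and all its lines belong to $G'(\xi_t\setminus\gamma)$. Otherwise it *fails*. A particle is *bad* if its cluster at some time $u\in[t,s]$ fails. It suffices to bound

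$$b_\varepsilon=\varepsilon^2\,\mathbb E\sum_{i\text{ bad}}\langle v_i(t)\rangle^2<\infty .$$

Consider the first failure of the cluster of a bad particle. Either it occurs at time $t$, or the particle belongs to a passing cluster $\gamma$ which merges with another cluster $\gamma'$. In the second case, removing $\gamma$ from $\xi_t$ does not change the motion of the other particles before the merger. This gives three contributions to $b_\varepsilon$.

*1. The particle fails as a singleton.* By (7.1) and (7.2), this contribution is small if $K,A$ are large and then $\eta$ is small.

*2. The cluster $\gamma'$ passes in the system $\xi_t\setminus\gamma$, and $\gamma\cup\gamma'$ fails in $\xi_t$.* The union has weight at most $2K$. By (3.2), its conditional intensity is at most $A^2$. Apply (3.3) to the union and parametrize it by a tree.

By Lemma 1 the union is simple outside a vanishing measure. By chaos at time $t$ and (7.2), the limit superior of this contribution is at most

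$$
\int d\ell\int d\mathcal T\;w(\mathcal T)\,\mathbb E\big[\Lambda(\mathcal T)\,\mathbb 1\{w(\mathcal T)>K\text{ or }\Lambda(\mathcal T)\ge A\}\big]+C'(K,A)\,\eta .
$$

By (6.2) and dominated convergence, this is small if $K,A$ are large and then $\eta$ is small.

*3. The cluster $\gamma'$ fails in the system $\xi_t\setminus\gamma$.* Apply (3.3) to $\gamma$ alone, and then (5.2). The contribution is at most

$$
\mathbb E\int_{G'}D(\ell)\,\mathbb 1\{\ell\text{ touches a particle of }\xi_t\text{ at a time when its cluster fails}\}\,d\ell .
$$

For each particle, the times at which its cluster fails form at most $K+1$ intervals. Each cluster conserves its weight, so at every time the sum of $1+|v_i|$ over failing clusters is at most $2\sum_{i\text{ bad}}\langle v_i(t)\rangle^2$. Hence (2.2) and (7.6) bound this contribution by $C\big(\tau+(K+1)\varepsilon\big)\,b_\varepsilon$.

This constant $C$ is independent of $t,K,A,\eta$. We choose $\tau_0$ with $C\tau_0\le1/4$. For small $\varepsilon$ the third contribution is then at most $b_\varepsilon/2$, and the proposition follows. ∎

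*Remark.* Nothing was assumed about collisions among bad particles, except that they conserve mass and energy.

Combining Proposition 2 with (2.3), we obtain for every test family

$$
\lim_{K,A\to\infty}\limsup_{\varepsilon\to0}\int dp\ \mathbb P\big(\text{a cluster which is not tame touches some }\ell_i^\varepsilon\text{ during }[t,s]\big)=0. \tag{7.7}
$$

### 7.4 The probability of a free flight

Take a test family at time $t$. Let $Y$ be a union of a bounded number of segments of its lines, with time intervals in $[t,s]$ depending measurably on $p$. Let $\psi\ge0$ be a bounded continuous function of $n$ variables. We write $\psi(\lambda)$ for its value at $(\lambda_t(\ell^\varepsilon_i|\xi_t))_i$, and $\psi(\Lambda)$ for its value at $(\Lambda_t(\ell_i^0))_i$.

**Proposition 3.** *If $\tau_0$ is small,*

$$
\lim_{\varepsilon\to0}\int dp\ \Big|\,\mathbb E\big[\psi(\lambda)\,\mathbb 1\{\text{no particle touches }Y\}\big]-e^{-\nu(Y)}\,\mathbb E\psi(\Lambda)\Big|=0 . \tag{7.8}
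$$

*Proof.* Put $|Y|=\int_Y\langle v\rangle\,du$. With $C_1$ from (6.3), let $\Delta$ be the smallest constant such that the limit superior of the integral in (7.8) is at most

$$\Delta\int dp\ e^{2C_1|Y|}\,\mathbb E\psi(\Lambda)$$

for all families, all $Y$ and all $\psi$. Chaos at time $t$ gives $\Delta\le1$. We show that $\Delta\le\Delta/2$.

Order the points of $Y$, segment by segment, and by time within each segment. If $Y$ is touched, let $\gamma$ be the cluster touching it at the first point in this order. Let $Y_<$ be the part of $Y$ before that point.

By (7.7), we may assume that $\gamma$ is $(K,A)$-tame, with an error vanishing as $K,A\to\infty$. By (3.3) and (5.2), tame clusters touch a given space-time point with probability at most $C'\varepsilon$. So we may neglect the initial points of the segments, and the contact is incoming.

Apply (3.3) to $\gamma$. Up to the errors just described, the first expectation in (7.8) equals

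$$
\mathbb E\psi(\lambda)-\int d\gamma\ \mathbb E\Big[\psi\big((\lambda_t(\ell_i^\varepsilon|\xi_t\cup\gamma))_i\big)\,\lambda_t(\gamma|\xi_t)\,\mathbb 1\{\lambda_t(\gamma|\xi_t)\le A\}\,\mathbb 1\{\text{no particle touches }Y_<\cup\gamma\}\Big].
$$

Here $\gamma$ stands also for its trajectories. It is parametrized by a vertex on $Y$ and a tree of weight at most $K$. The conditions that the tree be admissible and avoid $Y_<$ disappear in the limit, by Lemma 1.

The old lines and the lines of $\gamma$ form a test family. By (3.2) and chaos, we may therefore remove $\gamma$ from the argument of $\psi$, and replace $\lambda_t(\gamma|\xi_t)$ by the product over its initial lines. After smoothing the cutoff, the bracket is again of the type appearing in (7.8). Its new function $\psi'$ satisfies $\mathbb E\psi'(\Lambda)\le f(\gamma)\,\mathbb E\psi(\Lambda)$, with equality in the limit $A\to\infty$.

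On the other hand, Lemma 3 gives the corresponding identity for the claimed limit:

$$
e^{-\nu(Y)}=1-\int_Y\nu\,e^{-\nu(Y_<)}\,du=1-\int_Y du\int B\,d\omega\,dv_*\int d\mathcal T\,f(\mathcal T)\,e^{-\nu(Y_<)-\nu(\mathcal T)} .
$$

Subtract the two identities, and let $\varepsilon\to0$ and then $K,A\to\infty$. The segments of a tree satisfy $|\mathcal T|\le\tau w(\mathcal T)$. If $2C_1\tau_0\le\beta/2$, then (6.3) bounds the error by

$$
\Delta\int dp\ \mathbb E\psi(\Lambda)\int_YC_1\langle v\rangle\,e^{2C_1|Y_<|}\,du\le\frac\Delta2\int dp\ e^{2C_1|Y|}\,\mathbb E\psi(\Lambda).
$$

Hence $\Delta=0$. ∎

A simple configuration $\gamma\subset\xi_t$ is a cluster exactly when the other particles do not touch it. So (3.3), (5.2), Propositions 2 and 3, and Lemma 3 with $u=s$ give

$$
\int\varphi\,F_1(s)\longrightarrow\int\varphi\,f(s) \tag{7.9}
$$

for every continuous $\varphi$ with compact support.

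### 7.5 Proof of Theorem 2

We have to show that the gas is chaotic at time $s$. Let $Z$ be the states at time $s$ of a test family at time $s$. Below, probabilities include the integration over $p$.

**The backward perturbation.** We insert $Z$ at time $s$ and follow its effect backward. Let $\Gamma_0$ be the backward evolution of $Z$ alone on $[t,s]$.

Suppose that clusters $\gamma_1,\dots,\gamma_j$ of the original gas have been selected. Let $\Gamma_j$ be the backward evolution of $Z$ together with the states at time $s$ of these clusters. If some other cluster touches $\Gamma_j$, select as $\gamma_{j+1}$ the one which does so at the latest time $u_{j+1}$. Otherwise stop.

The times $u_j$ decrease. If the procedure stops after $m$ steps, the backward evolution of $\xi_s\cup Z$ consists of $\Gamma_m$ and of the unchanged trajectories of $\xi'=\xi_t\setminus\bigcup\gamma_j$. Therefore

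$$
\lambda_s(Z|\xi_s)=\frac{\lambda_t(\text{new}\,|\,\xi')}{\lambda_t(\text{old}\,|\,\xi')},\qquad\text{new}=\Gamma_m(t),\quad\text{old}=\gamma_1\cup\dots\cup\gamma_m . \tag{7.10}
$$

When the selected clusters are simple, parametrize each $\gamma_j$ by a backward vertex on $\Gamma_{j-1}$ and a tree rooted at the partner. Call the result a *chain*. By Lemma 1, for almost every chain and small $\varepsilon$, there are no contacts away from the vertices. Consequently:

- At the vertex of time $u_j$, the two particles of $\Gamma_j$ pass to the scattered lines.
- At a vertex of an old cluster, they scatter as before if both arrive. If only one arrives, it continues along its line.
- The only constraints on the chain are that the $u_j$ decrease, and that each new vertex lies on a part of $\Gamma_{j-1}$ which is not a trajectory of an old cluster.

In particular, $\Gamma_j$ consists of segments of the lines of a test family at time $t$.

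**The procedure stops.** Fix $k$ and $\delta>0$. Call step $j$ tame if $\gamma_j$ is $(K_j,A_j)$-tame in the system $\xi_t\setminus(\gamma_1\cup\dots\cup\gamma_{j-1})$. We choose the cutoffs successively.

Suppose the first $j-1$ steps are tame. By (3.2) and (3.3), the joint law of these clusters and of the remaining configuration is bounded by

$$A_1\cdots A_{j-1}\;d\gamma_1\cdots d\gamma_{j-1}\otimes\mathbb P .$$

So by (7.7) we can choose $K_j,A_j$ such that, in the limit, step $j$ selects a cluster which is not tame with probability at most $\delta/k$. Overlaps with $Z$ at time $s$ have vanishing probability.

By (3.3), chaos at time $t$ and (6.3), the probability of $k$ tame steps has limit superior at most

$$
\int dp\int_{k\text{-chains}}\prod_{j=1}^kf(\gamma_j)\le\int dp\ \frac{(C_1\tau)^k}{k!}\,\sup_{a\ge0}\Big[(w(Z)+a)^ke^{-\beta a/2}\Big]\le C'\Big(\frac{2C_1\tau}{\beta}\Big)^k .
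$$

Here $a$ stands for $\sum_jw(\gamma_j)$. Since $2C_1\tau_0\le\beta/2$, the right side is at most $C'2^{-k}$. Hence, outside an arbitrarily small probability, the procedure stops after a bounded number of tame steps.

**The limit law.** Apply (3.3) to all the selected clusters. A chain is the complete outcome of the procedure exactly when the remaining particles do not touch $Y=\Gamma_m\cup\gamma_1\cup\dots\cup\gamma_m$. Its weight is $\lambda_t(\text{old}\,|\,\xi')$, which is bounded on tame chains.

By Proposition 3 and chaos at time $t$, the law of the ratio (7.10) converges, in $dp$-measure, to the law of

$$
\frac{\Lambda(\text{new})}{\Lambda(\text{old})}\qquad\text{under the measure}\qquad d(\text{chain})\ e^{-\nu(Y)}\,\Lambda(\text{old})\ \mathbb P(d\Lambda). \tag{7.11}
$$

For almost every $p$ this measure has total mass one, because the procedure stops. The ratio takes values in $(0,\infty)$. When $Z$ is a single line $\ell$, we take (7.11) as the definition of $\Lambda_s(\ell)$.

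For several lines, a chain is obtained by merging, in time order, one chain for each line. Different chains have no line in common, so the measure in (7.11) is a product.

For small $\varepsilon$ the different chains do not touch each other. So (7.10) holds for every subset $Z_I$, with the clusters selected by the lines outside $I$ left unchanged. This gives the joint convergence required in Definition 2.

**The mean.** It remains to show that $\mathbb E\Lambda_s=f(s)$. We first check that $\lambda_s(z|\xi_s\setminus z)$ is tight for a typical particle $z\in\xi_s$.

By Proposition 2, we may assume that $z$ belongs to a $(K,A)$-tame cluster $\gamma$. Write $\xi'_t=\xi_t\setminus\gamma$, and let $\xi_s'$ be its evolution. Then

$$
\lambda_s(z|\xi_s\setminus z)=\frac{\lambda_t(\gamma|\xi'_t)}{\lambda_s(Z|\xi'_s)},\qquad Z=\gamma(s)\setminus z .
$$

The numerator is at most $A$. By (3.3), the law of $(\gamma,\xi_t')$ is bounded by $A\,d\gamma\otimes\mathbb P$.

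For almost every tree and small $\varepsilon$, the backward evolution of this $Z$ runs along lines of $\gamma$, as in the second item above. That is all we used about $\Gamma_0$ in proving (7.10) and in showing that the procedure stops. Since $0<\Lambda_t<\infty$, the denominator is bounded away from zero in probability. This proves tightness.

By (3.3), tightness means that for continuous $\varphi\ge0$ with compact support,

$$
\lim_{L\to\infty}\limsup_{\varepsilon\to0}\int\varphi(z)\,\mathbb E\big[\lambda_s(z|\xi_s)\,\mathbb 1\{\lambda_s(z|\xi_s)>L\}\big]\,dz=0 .
$$

Together with convergence in law, this gives $\int\varphi F_1(s)\to\int\varphi\,\mathbb E\Lambda_s$. Comparing with (7.9), we find $\mathbb E\Lambda_s=f(s)$ almost everywhere.

The gas is thus chaotic at every time $s\le\min(t+\tau_0,T)$. Since $\tau_0$ does not depend on $t$, finitely many steps cover $[0,T]$. ∎

### 7.6 Proof of Theorem 1

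Apply Theorem 2 to $n$ independent lines of bounded speed. By (3.1), $F_n(t,Z)\ge\mathbb E[\lambda_t(Z|\xi_t)\wedge L]$, and the right side converges in measure to $\mathbb E[\Lambda(Z)\wedge L]$. Letting $L\to\infty$, we obtain

$$\big(f(t)^{\otimes n}-F_n(t)\big)_+\longrightarrow0\quad\text{in }L^1 .$$

The number of particles is conserved, so $\int F_n(t)=\int F_n(0)\le\int f(t)^{\otimes n}$. Hence the negative part tends to zero as well. The law of large numbers follows from the cases $n=1,2$ and Chebyshev's inequality. ∎

## 8. Concluding remarks

1. As in [DHM1], the existence of the Boltzmann solution is a hypothesis. It holds for a short time for every datum below a Maxwellian, in any vessel, by the usual fixed point argument. Solutions satisfying it for all times have been constructed near equilibrium in strictly convex domains [Gu, KL]. For those solutions, if the datum is positive, Theorem 1 holds at every time.

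2. Unlike [DHM1], we obtain no rate of convergence. We also need $f_0>0$, since otherwise removing a particle may lead to a configuration of zero density. We have not treated data with vacuum regions, or a fixed number of particles.

3. Definition 2 distinguishes the past from the future. The lines of a test family may meet after time $t$, but not before. This is how the direction of time enters the proof.

4. The shape of the vessel is used only in Lemma 1 and in the Appendix. It affects how small $\varepsilon$ must be, but not the length $\tau_0$ of the time layers.

## A. Appendix (on the caustics)

Recall the function $\rho$ of (7.5). It depends on $(u,x)$, with $u\ge t$, and is defined for $r\le t-\theta$. Up to weights, it is the spatial density at time $r$ of the lines which reach the ball $|x_\ell(u)-x|\le4\varepsilon$. The wall can focus these lines, so $\rho$ need not be bounded uniformly in $\varepsilon$.

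**Lemma 5.** *(i) For every $\zeta>0$ there is a grid of cubes in $\mathbb R\times\mathbb R^3$ such that, for $\varepsilon$ small and all $(u,x)$, we have $\rho\le\rho_1+\rho_2$. Here $\rho_1\ge0$ is constant on the cubes, $0\le\rho_2\le\rho$, and*

$$
\int\rho_1\,dr\,dq\le C,\qquad\int\rho_2\,dr\,dq\le\zeta .
$$

*The constant $C$ does not depend on $\mathcal K',\theta,\zeta$.*

*(ii) For every $y\in\mathcal K$ we have $\int\rho(r,x_y(r))\,dr\le C'\varepsilon^{-3/2}$.*

*Proof.* Parametrize $\ell$ by its state $(x_0,v)$ at time $u$, and write $X(r,v)=x_\ell(r)$. The point $x_0$ ranges over a set of volume at most $C\varepsilon^3$.

(i) On a straight leg of the line, $\partial_vX(r)=E+(r-r_0)H$ for two matrices $E,H$. The flow is symplectic, so $E^TH$ is symmetric and $E,H$ have no common null vector. For $a\in\mathbb C^3$ it follows that

$$|(E+iH)a|^2=|Ea|^2+|Ha|^2\ge|a|^2/C',$$

uniformly on $\mathcal K'$. Thus the polynomial $J(r)=\det\partial_vX(r)$, of degree at most three, satisfies $|J(r_0+i)|\ge1/C'$. Therefore the times at which $|J|<\iota$ have measure at most $C'\iota^{1/3}$.

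Call $(\ell,r)$ *degenerate* if $|J(r)|<\iota$, or if $r$ is within $\iota$ of a reflection time. Let $\rho_2$ be the contribution of degenerate pairs to (7.5). The number of legs is bounded on $\mathcal K'$, so $\int\rho_2\le C'\iota^{1/3}$. Choose $\iota$ so that this is at most $\zeta$.

Near nondegenerate pairs, $X$ is uniformly $C^1$ and $\partial_vX$ is uniformly invertible. Divide velocity space into small cubes $\mathcal Q$, and time into much shorter intervals $I$. Suppose that $\mathcal Q\times I$ contains a nondegenerate pair, with determinant $J_0$. Then, for small $\varepsilon$, all relevant $x_0$ and all $r\in I$:

- the map $v\mapsto X(r,v)$ is injective on $\mathcal Q$, with Jacobian at least $|J_0|/2$;
- the $2\varepsilon$-neighbourhood of its image lies in a fixed parallelepiped $\mathcal P$ of volume $27|J_0||\mathcal Q|$.

The contribution of $\mathcal Q\times I$ to $\rho$ is therefore at most

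$$C\,|J_0|^{-1}\sup_{\mathcal Q}M^{1/4}\ \mathbb 1_{I\times\mathcal P}.$$

A sufficiently fine grid covers each $I\times\mathcal P$ with at most twice its volume. Replace the indicators by those of these covers, and sum to define $\rho_1$. Then

$$
\int\rho_1\le C\sum_{I,\mathcal Q}|I|\,|\mathcal Q|\,\sup_{\mathcal Q}M^{1/4}\le C .
$$

(ii) As in [PSS], we integrate over times and treat nearly collinear velocities separately. Fix $x_0$ and write $v=ce$ with $e\in S^2$. The backward path depends only on $e$, and the position on it is given by the arclength $L=c(u-r)$. Since $u-r\ge\theta$, we have $dc\,dr\le\theta^{-1}dL\,dr$.

Fix a leg of this path, with direction $e'$, and a leg of $y$, with velocity $v_y$. The set of $(L,r)$ for which the two points are within $2\varepsilon$ has area at most

$$C'\min\Big(\varepsilon,\ \frac{\varepsilon^2}{|e'\times v_y|}\Big).$$

If $|e'\times v_y|\ge\varepsilon^{1/2}$, this area is at most $C'\varepsilon^{3/2}$.

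Otherwise the set can be nonempty only if the straight lines carrying the two legs are within $C'\varepsilon^{1/2}$ of each other, in position and in direction. Here we use that $|v_y|$ is bounded below on $\mathcal K$. The map from the first leg to a later one is a local diffeomorphism of the space of oriented straight lines, uniformly on $\mathcal K'$. So the directions $e$ in question have measure at most $C'\varepsilon$, and they contribute at most $C'\varepsilon^2$.

Summing over the boundedly many legs and integrating in $x_0$, we obtain

$$\int\rho(r,x_y(r))\,dr\le C'\varepsilon^{-3}\big(\varepsilon^{3/2}+\varepsilon^2\big).\qquad∎$$
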